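\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{se}[prop]{}
\numberwithin{equation}{prop}

\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sh}{Sh}

\title{Superspecial points and the fundamental group\\
of Shimura varieties for $\GU(1,n-1)$}
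\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider compact Shimura varieties for $\GU(1,n-1)$, $n\geq3$, modulo an
inert prime $p$, and their \'etale coverings in which every superspecial point
splits completely. We show that such a covering comes from a subgroup of finite
index in a $p$-arithmetic group.

For $n\geq4$ we deduce that it is a congruence covering, both for groups of
hermitian forms and for groups attached to a division algebra of Drinfeld type.
This extends Ihara's theorem on modular curves to ball quotients of any
dimension $\geq3$. For the division algebras the main step is a proof of Serre's
congruence subgroup conjecture for their $S$-arithmetic special unitary groups.
\end{abstract}

\section*{Introduction}

The subject of this paper is the \'etale fundamental group of a unitary Shimura
variety in characteristic $p$. Such a variety is the reduction of a ball
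quotient, and it can have many coverings which do not come from level
structures. We show that the splitting of the superspecial points excludes these
coverings.

The model for this result is due to Ihara. He proves in \cite{Ih1} that the
complete modular curve of level $N$ over $\F_{p^2}$ has no nontrivial \'etale
covering in which all supersingular points split completely. His proof has two
parts. First, coverings of this kind are related to subgroups of finite index in
$\SL_2(\Z[1/p])$. Second, these are congruence subgroups by Mennicke \cite{Me}
and Serre \cite{Se}. The first part is extended to Shimura curves in \cite{Ih2}.
We know of no published analogue for ball quotients of higher dimension.

The second part is an instance of the congruence subgroup problem. Serre's
conjecture predicts that the congruence kernel of a simply connected simple
group is finite if the $S$-rank is at least $2$ and the group is isotropic at
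the finite places in $S$. For hermitian forms in at least four variables over a
field this is known by work of Rapinchuk and Tomanov (\cite{Ra}, \cite{To}), and
the kernel is computed by Prasad and Rapinchuk \cite{PR1}. The proofs use large
semisimple subgroups. The special unitary group of a division algebra need not
have any proper semisimple subgroup. For finite $S$ this case is left open in
the survey \cite{PR2}, and we are not aware of a later treatment.

\medskip
We fix the following data. Let $F$ be a totally real field, $K$ an imaginary
quadratic field and $E=FK$. Let $B$ be a central simple $E$-algebra of degree
$n\geq3$ with an involution $\dagger$ of the second kind, and let
$H=\SU(B,\dagger)$, a group over $F$. We assume that $H$ is anisotropic, of
signature $(1,n-1)$ at one real place, and compact at the others. Let $G$ be the
$\Q$-group of unitary similitudes with rational multiplier. It belongs to a PEL
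datum (\cite{Ko}), with signature $(1,n-1)$ at one and $(0,n)$ at the other
embeddings of $E$ extending a fixed embedding of $K$. We write $\Sh_C$ for the
Shimura variety of level $C\subset G(\A_f)$.

All levels are assumed to lie in a principal congruence subgroup at an auxiliary
odd prime, distinct from the other primes under discussion. Then $C$ is neat,
the group $\Gamma=G(\Q)\cap C$ lies in $H(F)$, and the neutral component of
$\Sh_C$ over $\CC$ is the compact quotient
$$X=\Gamma\backslash\BB$$
of the complex ball of dimension $n-1$. Let $S$ be a finite set of finite places
of $F$ such that $C\cap H(\A_{F,f})=C_S\times C^S$ with
$C_S\subset H_S=\prod_{w\in S}H(F_w)$. We put $\Gamma_S=H(F)\cap C^S$, the
intersection being taken away from $S$.

Let $p$ be an odd prime which is totally split in $F$ and inert in $K$, and at
which the PEL datum is unramified. Let $C=C_pC^p$ with $C_p$ hyperspecial. We
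put $k=\overline{\F}_p$ and $W=W(k)$, and we fix an isomorphism $\CC\cong\CC_p$.
The indefinite real place of $F$ then determines a place $v$ above $p$. The
variety $\Sh_C$ has a smooth projective model $\cS$ over $\Z_{p^2}$ (\cite{Ko},
\cite{La}). Let $\cX$ be the component of $\cS_W$ corresponding to $X$. Its
special fibre has a natural form $X_0$ over $\F_{p^2}$ on which all superspecial
points are rational (\ref{frob}).

We call a connected finite \'etale covering $X_0'\to X_0$ \emph{split} if every
point above a superspecial point is $\F_{p^2}$-rational. A split covering is
geometrically connected and lifts uniquely to $\cX$. It therefore defines a
subgroup $\Gamma'\subset\Gamma$ of finite index, up to conjugacy.

\medskip
Our results are as follows.

\begin{theorem}\label{A}
Let $\Gamma'\subset\Gamma$ be the group of a split covering of $X_0$. Then there
is a normal subgroup $\Delta$ of finite index in $\Gamma_{\{v\}}$ with
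$\Delta\cap\Gamma\subset\Gamma'$.
\end{theorem}

We say that $B$ is \emph{of Drinfeld type} if $F=\Q$ and $B$ is ramified exactly
at the two places of $K$ above one split prime $q$, with invariants $1/n$ and
$-1/n$. Then $B$ is a division algebra. For every $n$, $K$ and split $q$ such an
algebra exists, and it has involutions of signature $(1,n-1)$.

\begin{theorem}\label{B}
Let $B$ be of Drinfeld type and $n\geq4$. Let $S$ be a nonempty finite set of
primes with $q\notin S$. Then every $S$-arithmetic subgroup of $H(\Q)$ is an
$S$-congruence subgroup.
\end{theorem}

Since $H(\R)$ has rank $1$ and $q$ is the only prime at which $H$ is
anisotropic, these are all the finite sets $S$ for which Serre's conjecture
predicts a finite congruence kernel.

\begin{theorem}\label{C}
Let $n\geq4$, and assume that $B=M_n(E)$ or that $B$ is of Drinfeld type.
\begin{enumerate}
\item[a)] The group of every split covering of $X_0$ is a congruence subgroup of
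level prime to $v$.
\item[b)] Let $B$ be of Drinfeld type, and let $R\subset\pi_1(X_0)$ be the
closed normal subgroup generated by the Frobenius elements of the superspecial
points. Then the tower of levels prime to $p$ induces an isomorphism
$$\pi_1(X_0)/R\cong C^p\cap H(\A_f^p).$$
\end{enumerate}
\end{theorem}

Both Theorem~\ref{A} and Theorem~\ref{B} are proved by pulling a covering back
to a Rapoport--Zink space. In Sections \ref{dl} and \ref{rz} we show that a
split covering becomes trivial on the space uniformizing the supersingular
locus. Here we use the stratification by Deligne--Lusztig varieties, indexed by
a Bruhat--Tits building, of Vollaard \cite{Vo} and Vollaard--Wedhorn \cite{VW}.
Section~\ref{hecke} passes from the supersingular locus to the whole variety and
proves Theorem~\ref{A}. Sections \ref{omega} and \ref{csp} take place at the
prime $q$ and prove Theorem~\ref{B}. They combine the $q$-adic uniformization of
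$X$ with the argument of Scholze and Weinstein (\cite{SW} \S7.3) on equivariant
coverings of Drinfeld's space. Theorem~\ref{C} is deduced in Section~\ref{end}.

Two restrictions deserve comment. We take $p$ inert because Section~\ref{hecke}
needs a supersingular locus of positive dimension. We need $n\geq4$ in Theorems
\ref{B} and \ref{C} only in order to quote the congruence subgroup property for
hermitian forms.

\section{Coverings of the Deligne--Lusztig varieties}\label{dl}

\begin{se}\label{glue}
Throughout, $\Phi$ denotes a finite group, and torsors are \'etale
$\Phi$-torsors. Let $T$ be a torsor on a $k$-scheme $Z$ locally of finite type,
and let $(Z_i)$ be a locally finite closed covering of $Z$. Sections of $T$ over
the $Z_i$ which agree at the $k$-points of the $Z_i\cap Z_j$ come from a section
over $Z$. Indeed, the union of their images is closed and its $\Phi$-translates
form a partition of $T$. So it is also open, and it maps isomorphically onto
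$Z$.
\end{se}

\begin{se}
Let $V$ be a nondegenerate hermitian space over $\F_{p^2}$ of dimension $2d+1$.
We extend the form to $V_k$, linearly in the first and $p$-linearly in the
second variable. Let $\tau$ be the Frobenius of $V_k$ over $\F_{p^2}$. For a
subspace $U\subset V_k$ we have $(U^\perp)^\perp=\tau U$. A subspace is called
rational if it is $\tau$-stable. The subvariety
$$Y(V)=\{U\mid \dim U=d+1,\ U^\perp\subset U\}$$
of the Grassmannian is defined over $\F_{p^2}$. It is smooth, projective and
geometrically irreducible of dimension $d$. For $d=1$ it is the Fermat curve of
degree $p+1$, which has $p^3+1$ rational points (\cite{Vo} \S\S2--4).

For a rational totally isotropic subspace $I$, the locus
$Y_I=\{U\in Y(V)\mid U\subset I^\perp\}$ is isomorphic to $Y(I^\perp/I)$ over
$\F_{p^2}$.
\end{se}

\begin{lem}\label{hyp}
Let $I$ be a rational totally isotropic subspace of dimension $d$. Then
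$$\{U\in Y(V)\mid U\cap I\neq0\}=\bigcup_x Y_x,$$
where $x$ runs through the rational lines in $I$.
\end{lem}

\begin{proof}
If $U\subset x^\perp$, then $x\subset U^\perp\subset U$. This gives one
inclusion.

Let $U\in Y(V)(k)$ and put $a=\dim(U\cap I)$ and $b=\dim(U^\perp\cap I)$, so
that $b\leq a$. Taking the orthogonal complements of $U+I$ and of $U^\perp+I$
gives
$$\dim(U^\perp\cap I^\perp)=a,\qquad
\dim(U\cap I^\perp)=\dim(\tau U\cap I^\perp)=b+1.$$
Suppose that $b<a$. Then the two $a$-dimensional subspaces $U\cap I$ and
$U^\perp\cap I^\perp$ of $U\cap I^\perp$ are both equal to $U\cap I^\perp$.
Hence $U\cap I\subset U^\perp$, which contradicts $b<a$. Thus
$U\cap I=U^\perp\cap I$.

From $U^\perp\subset U$ we get $U^\perp\subset\tau U$, so
$U\cap I\subset\tau(U\cap I)$. Therefore $U\cap I$ is rational. If it is
nonzero, it contains a rational line $x$. As $x\subset U^\perp$, we have
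$\tau U\subset x^\perp$, and hence $U\subset x^\perp$.
\end{proof}

\begin{prop}\label{dltriv}
Let $T$ be a torsor on $Y(V)$ over $\F_{p^2}$ which is trivial at every
$\F_{p^2}$-rational point. Then $T_k$ is trivial.
\end{prop}

\begin{proof}
We use induction on $d$. For $d=0$ there is nothing to prove.

For $d=1$ we use the familiar argument for maximal curves. A connected component
$T'$ of $T$, of degree $m$, has $m(p^3+1)$ rational points. In particular it is
geometrically connected. Its genus $g$ satisfies $2g-2=m(p^2-p-2)$. The Weil
bound gives
$$m(p^3+1)\leq p^2+1+2pg=(p+1)^2+m(p^3-p^2-2p).$$
This says $m(p+1)^2\leq(p+1)^2$, so $m=1$.

Let $d\geq2$, and let $D=\bigcup_xY_x$ be as in Lemma~\ref{hyp}. By that lemma,
$D$ is the support of a hyperplane section for the Pl\"ucker embedding. All
$Y_x$ contain the point $I^\perp$. Fix a point $t$ of $T_k$ above it. By
induction $T_k$ has a section through $t$ over each $Y_x$. The intersections
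$Y_x\cap Y_{x'}=Y_{x+x'}$ are connected and contain $I^\perp$, so these sections
agree on them. By \ref{glue} the torsor $T_k$ is trivial over $D$.

A connected component $T'$ of $T_k$ is smooth and projective of dimension
$\geq2$. The preimage of $D$ in $T'$ supports an ample divisor and is therefore
connected. Since it is a disjoint union of copies of $D$, the degree of $T'$ is
$1$.
\end{proof}

\section{Coverings of the supersingular locus}\label{rz}

\begin{se}\label{eo}
The special fibre $\cS_k$ has $n$ Ekedahl--Oort strata, of dimensions
$0,\dots,n-1$. Their closures form a chain
$$Z_0\subset Z_1\subset\dots\subset Z_{n-1}=\cS_k.$$
Here $Z_0$ is the superspecial locus, and $Z_e$ with
$e=\lfloor(n-1)/2\rfloor\geq1$ is the supersingular locus (\cite{BW},
\cite{VW}). The Hodge line bundle $\omega$ is ample on $\cS$. For $j\geq1$ a
positive power of $\omega$ has a section on $Z_j$ with zero set $Z_{j-1}$
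(\cite{Bo}, \cite{GK}). By Serre vanishing a power of this section lifts to a
section $h_j$ on $\cS_W$. Hence, as sets,
\begin{equation}\label{ci}
Z_j=\{p=h_{n-1}=\dots=h_{j+1}=0\}.
\end{equation}
In particular every connected component of $\cS_k$ contains a superspecial
point.
\end{se}

\begin{se}\label{unif}
Let $\M$ be the supersingular Rapoport--Zink space of our PEL datum. Let
$M_{C_p'}$, for $C_p'\subset C_p$ open, be the tower of coverings of its generic
fibre. By \cite{RZ} Thm.~6.30, the completion of $\cS_W$ along $Z_e$ is a finite
disjoint union of quotients $\Theta_j\backslash\M$, where the $\Theta_j$ are
discrete groups of self-quasi-isogenies of the framing object. We call the
preimage of $Z_e$ under specialization the \emph{tube}. By \cite{RZ} Thm.~6.36,
the tube in $\Sh_{C_p'C^p}$ is $\coprod_j\Theta_j\backslash M_{C_p'}$,
compatibly with the Hecke action of $G(\Q_p)$.

By Morita equivalence, the $p$-divisible groups in question are products of
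unitary $p$-divisible groups, one for each place of $F$ above $p$. The factor at
$v$ has signature $(1,n-1)$. The other factors have signature $(0,n)$; they are
superspecial and rigid. If we fix these other factors and the valuation of the
multiplier of the quasi-isogeny, we obtain an open and closed formal subscheme
$\N$ of $\M$. We call the nonempty $\N$ the \emph{pieces} of $\M$. The Hecke
action of $H(F_v)$ changes neither the other factors nor this valuation. So it
preserves the part of the tower lying above each piece.
\end{se}

\begin{se}\label{bt}
Let $\mathsf F$ and $\mathsf V$ be Frobenius and Verschiebung on the covariant
isocrystal, and let $\tau=\mathsf V^{-1}\mathsf F$. A point is superspecial if
its Dieudonn\'e lattice is $\tau$-stable. We use the following description of a
piece $\N$. It is proved on points in \cite{Vo} \S\S2--3 and for schemes in
\cite{VW}.

The scheme $\N_{red}$ has a locally finite covering by closed subvarieties
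$Y_\Lambda$, indexed by certain $\tau$-stable lattices $\Lambda$, with these
properties.
\begin{enumerate}
\item[a)] $Y_\Lambda\cong Y(V_\Lambda)_k$ for a hermitian space $V_\Lambda$ of
odd dimension. The action of $\tau$ on Dieudonn\'e lattices corresponds to the
Frobenius of $Y(V_\Lambda)$.
\item[b)] If $\Lambda\subset\Lambda'$, then $Y_\Lambda\subset Y_{\Lambda'}$. If
$Y_\Lambda\cap Y_{\Lambda'}$ is nonempty, then $\Lambda\cap\Lambda'$ is one of
the indices and $Y_\Lambda\cap Y_{\Lambda'}=Y_{\Lambda\cap\Lambda'}$.
\item[c)] The simplicial complex of chains of these lattices is the
Bruhat--Tits building of a special unitary group over $\Q_p$.
\end{enumerate}
In particular $\N$ is connected.
\end{se}

\begin{se}\label{frob}
Let $\varphi$ be the endomorphism of $\cS_k$ which replaces an abelian variety
$A$ by $A^{(p^2)}$ and transports the level structure by $p^{-1}$ times the
relative Frobenius $A\to A^{(p^2)}$. It differs from the Frobenius of
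$\cS_{\F_{p^2}}$ by an automorphism of finite order, given by a central element
of $G(\A_f^p)$. Hence it is the Frobenius of a form of $\cS_k$ over $\F_{p^2}$.

The uniformization maps transport level structures along quasi-isogenies. So
under them $\varphi$ corresponds to the operator $p\mathsf V^{-2}=\tau$ on
Dieudonn\'e lattices. Thus $\varphi$ fixes all superspecial points, and by
\ref{eo} it preserves every connected component. This defines the form $X_0$ of
$\cX_k$. By \ref{bt} a), each map $Y_\Lambda\to\cX_k$ arising from \ref{unif}
descends to a map $Y(V_\Lambda)\to X_0$ over $\F_{p^2}$, which sends rational
points to superspecial points.
\end{se}

\begin{prop}\label{rztriv}
Let $T_0$ be a torsor on $X_0$ which is trivial at every superspecial point. Let
$T$ be its lift to $\cX$, extended by the trivial torsor to the other components
of $\cS_W$. Then the pullback of $T$ under each uniformization map is trivial on
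every piece $\N$.
\end{prop}

\begin{proof}
It is enough to treat $\N_{red}$, and we may assume that it maps to $\cX_k$. By
\ref{frob} and Proposition~\ref{dltriv}, the torsor is trivial on each
$Y_\Lambda$. These varieties are connected. So for $\Lambda\subset\Lambda'$ the
restriction of sections $T(Y_{\Lambda'})\to T(Y_\Lambda)$ is bijective.

The sets $T(Y_\Lambda)$ therefore form a local system on the building of
\ref{bt} c). The building is contractible, so there is a family of sections
compatible with all restrictions. By \ref{bt} b) and \ref{glue} it comes from a
section over $\N_{red}$.
\end{proof}

\section{Hecke structures on coverings}\label{hecke}

\begin{se}\label{tower}
Let $S$ be a finite set of finite places as in the introduction. For an open
subgroup $U\subset C_S$, strong approximation gives
$$X_U:=(\Gamma\cap U)\backslash\BB=\Gamma_S\backslash(\BB\times H_S/U).$$
The group $H_S$ acts on $X_\infty=\varprojlim X_U$ from the right. If
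$C'\subset C$ is a level with $C'\cap H(\A_{F,f})=U\times C^S$, then $X_U$ is
the neutral component of $\Sh_{C'}$, and this action is the Hecke action.

Let $T$ be a torsor on $X$ and $T_\infty=T\times_XX_\infty$. An \emph{$S$-Hecke
structure} on $T$ is a lift of the action of $H_S$ to the torsor $T_\infty$
whose restriction to $C_S$ is the action on the second factor.
\end{se}

\begin{lem}\label{dict}
A torsor $T$ on $X$ has an $S$-Hecke structure if and only if its monodromy
$\rho\colon\Gamma\to\Phi$ extends to a homomorphism $\Gamma_S\to\Phi$.
\end{lem}

\begin{proof}
If $\rho$ extends, the pullback of $T$ to $X_U$ is
$\Gamma_S\backslash(\BB\times H_S/U\times\Phi)$. Right translations by $H_S$
give a Hecke structure, which is algebraic by the Riemann existence theorem.

Conversely, the maps $j\colon\BB\to X_U$, $z\mapsto[z,1]$, satisfy
$j(\gamma z)=j(z)\gamma^{-1}$ for $\gamma\in\Gamma_S$. A Hecke structure thus
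gives an action of $\Gamma_S$ on the trivial torsor $j^*T$ over $\BB$, extending
the natural action of $\Gamma$. This action is given by a homomorphism
$\Gamma_S\to\Phi$ extending $\rho$.
\end{proof}

We put $L=W[1/p]$. For a finite \'etale covering $Y$ of $\cS_L$, we denote by
$Y^\circ\subset Y^{an}$ the preimage of the tube.

\begin{lem}\label{conn}
If $Y$ is connected, then $Y^\circ$ is nonempty and connected. Consequently the
functor $Y\mapsto Y^\circ$, from finite \'etale coverings of $\cS_L$ to finite
\'etale coverings of the tube, is fully faithful.
\end{lem}

\begin{proof}
Let $\cY$ be the normalization of $\cS_W$ in $Y$. It is integral of dimension
$n$ and finite over $\cS_W$. Let $Z\subset\cY$ be the preimage of $Z_e$.

Let $A$ be the completion of $\bigoplus_{m\geq0}H^0(\cY,\omega^m)$ at its
homogeneous maximal ideal. By excellence it is a normal local domain, and its
dimension is $n+1$. By \eqref{ci} the cone over $Z$ is defined by $n-e$
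equations. Grothendieck's connectedness theorem (\cite{SGA2} XIII, 2.1) says
that the zero set of $c\leq m-2$ non-units in a complete local domain of
dimension $m$ is nonempty and connected after removing the closed point. It
applies because $e\geq1$. Hence $Z$ is nonempty and connected.

The space $Y^\circ$ is the generic fibre of the completion of $\cY$ along $Z$.
This formal scheme is normal and flat. So functions on $Y^\circ$ which are
bounded by $1$ are formal functions (\cite{dJ} Thm.~7.4.1). Applying this to
idempotents shows that $Y^\circ$ is connected.

Thus $\pi_0(Y^\circ)=\pi_0(Y)$ for every $Y$. A morphism $Y_1\to Y_2$ is the
same as a union of components of $Y_1\times_{\cS_L}Y_2$ of degree one over
$Y_1$, and likewise over the tube. This proves the second assertion.
\end{proof}

\begin{prop}\label{equiv}
Let $T$ be a torsor on $\cS_W$ whose pullback under each uniformization map is
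trivial on every piece. Then its restriction to $X$ has a $\{v\}$-Hecke
structure.
\end{prop}

\begin{proof}
Let $g\in H(F_v)$ and let $C_p'\subset C_p\cap gC_pg^{-1}$ be open. Let
$$\pi,\pi_g\colon\Sh_{C_p'C^p}\to\Sh_C$$
be the projection and the Hecke translation by $g$, both over $L$. We use the
same letters for the maps $M_{C_p'}\to M_{C_p}$.

Fix one of the uniformization maps. By \ref{unif}, the generic fibre of a piece
$\N$ has the same preimage under $\pi$ and $\pi_g$. Over this preimage both
$\pi^*T$ and $\pi_g^*T$ are canonically the constant torsor with fibre $T(\N)$.
The identity maps of the sets $T(\N)$ therefore define an isomorphism
$$a_g\colon\pi^*T\xrightarrow{\ \sim\ }\pi_g^*T$$
on $M_{C_p'}$. It commutes with $\Theta_j$, so it descends to the tube in
$\Sh_{C_p'C^p}$. By construction the $a_g$ are compatible with shrinking $C_p'$,
they satisfy the cocycle relation, and $a_g$ is the identity for $g\in C_p$.

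By Lemma~\ref{conn}, each $a_g$ extends uniquely to an isomorphism of torsors on
$\Sh_{C_p'C^p}$. By uniqueness the extensions satisfy the same relations. After
base change to $\CC$ and restriction to the neutral components they form a Hecke
structure.
\end{proof}

\begin{se}
{\it Proof of Theorem \ref{A}.}
The Galois closure of a split covering is a component of one of its fibre
powers, so it is split as well. It is a torsor $T_0$ under its Galois group
$\Phi$, and $T_0$ is trivial at all superspecial points. Let
$\rho\colon\Gamma\to\Phi$ be the monodromy of its lift. Then
$\ker\rho\subset\Gamma'$. By Propositions \ref{rztriv} and \ref{equiv} and
Lemma~\ref{dict}, the homomorphism $\rho$ extends to $\Gamma_{\{v\}}$. We take
for $\Delta$ the kernel of the extension.\hfill$\Box$
\end{se}

\section{Equivariant coverings of Drinfeld's space}\label{omega}

\begin{se}\label{lift}
Let $q$ be a prime and $J=\SL_n(\Q_q)$. Let $\Omega$ be Drinfeld's space of
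dimension $n-1$ over $\CC_q$. We write it as an increasing union of connected
affinoids $\Omega_m$ which are stable under $\SL_n(\Z_q)$.

We use the following rigidity property (\cite{Be} Key Lemma~7.2, \cite{Sc1}
\S2). Let a profinite group act continuously on an affinoid, and let a finite
\'etale covering of the affinoid be given. Then the action of some open subgroup
lifts to a continuous action on the covering, and any two continuous lifts agree
on an open subgroup. By the second statement, a small enough open subgroup
commutes with any given finite group of automorphisms of the covering.
\end{se}

\begin{prop}\label{ext}
Let $\Theta\subset J$ be a dense subgroup and $P$ a $\Theta$-equivariant torsor
on $\Omega$. Then there is a topological central extension
$$1\to A\to\tilde J\to J\to1$$
with $A$ finite, such that $\tilde J$ acts continuously on the torsor $P$ over
the action of $J$, and such that the extension splits, as an extension of
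abstract groups, over a subgroup of finite index in $\Theta$.
\end{prop}

\begin{proof}
Let $N_m$ be the automorphism group of the torsor $P|\Omega_m$. Since the
$\Omega_m$ are connected, restriction makes the $N_m$ a decreasing sequence of
finite groups. Choose $m_0$ such that $N_m=N$ is constant for $m\geq m_0$. Then
$N$ is the automorphism group of $P$. By \ref{lift}, an open subgroup $J_m$ of
$J$ acts continuously on the torsor $P|\Omega_m$.

Let $g\in J$. For $m\geq m_0$ consider the set of morphisms of torsors
$P|\Omega_m\to P$ lying over $g$. It is nonempty because $J=\Theta J_m$, and so
it is a principal homogeneous set under $N$. The restriction maps between these
sets are therefore bijective. Hence $g$ lifts to $P$, and a lift over
$\Omega_{m_0}$ extends uniquely to $\Omega$. The group $J^*$ of all lifts of
elements of $J$ is thus an extension of $J$ by $N$.

The action of $J_{m_0}$ on $P|\Omega_{m_0}$ extends to a homomorphism
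$s\colon J_{m_0}\to J^*$. For $m\geq m_0$ it agrees with the action of $J_m$ on
a small open subgroup. This holds over $\Omega_{m_0}$ by \ref{lift}, and then
over $\Omega_m$ by connectedness. So $s$ is a continuous action on $P$. Again by
\ref{lift}, each conjugate of $s$ by an element of $J^*$ agrees with $s$ near
the identity. The images under $s$ of open subgroups therefore define a group
topology on $J^*$. For this topology $J^*\to J$ is a finite covering and $J^*$
acts continuously on $P$.

Let $\tilde J$ be the centralizer of $N$ in $J^*$. It is open and of finite
index. It maps onto $J$, since $J$ has no proper subgroup of finite index. The
kernel $A=\tilde J\cap N$ is central. Finally, the given action of $\Theta$ is a
homomorphism $\Theta\to J^*$, and a subgroup of finite index is mapped into
$\tilde J$.
\end{proof}

\begin{se}\label{twin}
Let $D$ be the central division algebra over $\Q_q$ of invariant $1/n$, with
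maximal order $O_D$ and uniformizer $\Pi$. Let $D^1$ be the group of elements of
reduced norm $1$. Drinfeld's coverings $\Sigma_i\to\Omega$ are finite \'etale
and Galois with group $O_D^\times/(1+\Pi^iO_D)$.

The Drinfeld space $M_\infty$ of infinite level over $\CC_q$ has commuting
actions of $\GL_n(\Q_q)$ and $D^\times$. It is a $\GL_n(\Q_q)$-equivariant
pro-\'etale $D^\times$-torsor over $\Omega$. Through its identification with the
Lubin--Tate space of infinite level, it is also a pro-\'etale
$\GL_n(\Q_q)$-torsor over $\PP^{n-1}$ (\cite{Fa}, \cite{SW} \S7.2). There is a
determinant map $M_\infty\to\Q_q^\times$, and the two groups act on its target
through $\det^{\pm1}$ and $\operatorname{Nrd}^{\pm1}$ (\cite{SW} \S6.4). Both
characters are surjective. So a fibre $M^1$ of this map is a $D^1$-torsor over
$\Omega$ and a $J$-torsor over $\PP^{n-1}$.
\end{se}

The next statement is the analogue for $\SL_n$ of the theorem in \cite{SW}
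\S7.3, and the proof is theirs.

\begin{prop}\label{sw}
Let $P$ be a torsor on $\Omega$ with a continuous action of $J$. Then $P$
becomes trivial on $\Sigma_i$ for some $i$.
\end{prop}

\begin{proof}
The action of $J$ is a descent datum on $P\times_\Omega M^1$ relative to
$M^1\to\PP^{n-1}$. Finite \'etale coverings satisfy pro-\'etale descent
(\cite{Sc2} Prop.~9.7, Lem.~15.6). So this torsor comes from a torsor on the
analytic space $\PP^{n-1}$, which is trivial by GAGA. We obtain an
$\Omega$-morphism $\sigma\colon M^1\to P$.

Over each $\Omega_m$, quasi-compactness shows that $\sigma$ factors through the
quotient of $M^1$ by an open normal subgroup of $D^1$. Let
$D_i=D^1\cap(1+\Pi^iO_D)$. It follows that the set of points of $\Omega$ above
which $\sigma$ is $D_i$-invariant is open and closed, and that it is nonempty
for large $i$. As $\Omega$ is connected, $\sigma$ factors through $M^1/D_i$ for
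some $i$. This space is open and closed in $\Sigma_i$. Since $\Sigma_i$ is
Galois over $\Omega$, the torsor $P$ is trivial on every component of
$\Sigma_i$.
\end{proof}

\section{The congruence subgroup property for algebras of Drinfeld type}
\label{csp}

We quote the following facts on hermitian forms.

\begin{thm}\label{known}
Let $H'$ be the special unitary group of a nondegenerate hermitian form in
$n\geq4$ variables relative to a quadratic extension of a number field $F$. Let
$S$ be a nonempty finite set of finite places of $F$.
\begin{enumerate}
\item[a)] A topological central extension of $H'(\A_{F,f}^S)$ by $\R/\Z$ which
splits over $H'(F)$ is split.
\item[b)] If the sum of the ranks of $H'$ at the places in $S$ and at infinity
is at least $2$, then every $S$-arithmetic subgroup of $H'(F)$ is an
$S$-congruence subgroup.
\end{enumerate}
\end{thm}

Part a) is the vanishing of the metaplectic kernel (\cite{PR1} Main Theorem),
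which applies because $H'$ is isotropic at every finite place. In b) the
congruence kernel is central (\cite{Ra}, \cite{To}, \cite{PlR} \S9.5). As
$H'(F)$ is projectively simple, the kernel is then dual to the metaplectic
kernel (\cite{PlR} Ch.~9).

\begin{se}\label{cd}
For the rest of this section let $B$, $q$ and $S$ be as in Theorem~\ref{B}. Then
$G(\Q_q)\cong D^\times\times\Q_q^\times$. Let $C_q=O_D^\times\times\Z_q^\times$
and $C_{q,i}=(1+\Pi^iO_D)\times\Z_q^\times$. The uniformization theorem at $q$
(\cite{RZ} Thm.~6.50 and Thm.~6.36, \cite{Va}) reads as follows.

There is an inner form $G'$ of $G$, compact modulo centre at infinity, with
$$G'(\Q_q)=\GL_n(\Q_q)\times\Q_q^\times,\qquad G'(\A_f^q)=G(\A_f^q).$$
For a suitable isomorphism $\CC\cong\CC_q$ there are isomorphisms
\begin{equation}\label{cdeq}
\Sh_{C_qC^q}^{an}\cong
G'(\Q)\backslash\bigl(\Omega\times\Z^2\times G(\A_f^q)/C^q\bigr),
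\end{equation}
compatible with change of $C^q$ and with the action of $G(\A_f^q)$. The group
$G'(\Q_q)$ acts on $\Z^2$ by translations, and an element acts trivially exactly
if its determinant and its multiplier are units. At level $C_{q,i}$ the same
holds with each copy of $\Omega$ replaced by its covering $\Sigma_i$.

Let $H'$ be the derived group of $G'$. It is the special unitary group of a
central simple $K$-algebra which is split at every place. Hence $H'$ is the
group of a definite hermitian form in $n$ variables, and $H'(\Q_q)=J$. We put
$S'=S\cup\{q\}$. Theorem~\ref{known} a) applies to $(H',S)$, and
Theorem~\ref{known} b) applies to $(H',S')$.
\end{se}

The following argument goes back to Deligne \cite{De}.

\begin{lem}\label{split}
Let $\tilde J$ be a topological central extension of $J$ by a finite group $A$.
If it splits over an $S'$-arithmetic subgroup $\Theta$ of $H'(\Q)$, then it has
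a continuous splitting over $J$.
\end{lem}

\begin{proof}
Let $\tilde H\subset\tilde J$ be the preimage of $H'(\Q)$, and let
$s\colon\Theta\to\tilde H$ be a splitting. Two splittings over $S'$-arithmetic
groups differ by a homomorphism to $A$ where both are defined. So they agree on
a subgroup of finite index. Hence the groups $s(\Theta')$, with $\Theta'$ of
finite index in $\Theta$, are a basis of neighbourhoods of the identity for a
group topology on $\tilde H$.

By Theorem~\ref{known} b) and strong approximation, the completion $\hat H$ of
$\tilde H$ is a topological central extension of $H'(\A_f^{S'})$ by $A$. Then
$$(\tilde J\times\hat H)/\{(a,a)\mid a\in A\}$$
is a topological central extension of $H'(\A_f^S)$ by $A$ whose restriction to
$J$ is $\tilde J$. The diagonal embedding of $\tilde H$ splits it over $H'(\Q)$.

By Theorem~\ref{known} a), its pushout along any character $A\to\R/\Z$ is split.
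Thus every character of $A$ extends to a continuous character of $\tilde J$. The
common kernel of these extensions is closed and meets $A$ trivially. It contains
all commutators, so it maps onto the perfect group $J$. By the open mapping
theorem it is the image of a continuous splitting.
\end{proof}

\begin{se}
{\it Proof of Theorem \ref{B}.}
We fix a level $C=C_q\times\tilde C_S\times C^{S'}$, with $\tilde C_S$ compact
open in $\prod_{w\in S}G(\Q_w)$. Every $S$-arithmetic subgroup contains the
kernel of a homomorphism $\rho\colon\Gamma_S\to\Phi$ to a finite group. We have
to show that $\rho$ is trivial on an $S$-congruence subgroup. Let $T$ be the
torsor on $X$ with monodromy $\rho|\Gamma$, equipped with the $S$-Hecke
structure of Lemma~\ref{dict}.

Choose $\nu\in\Z^2$ and $h\in G(\A_f^q)$ such that $u(z)=[z,\nu,h]$ maps
$\Omega$ to $X^{an}$ in \eqref{cdeq}. The same formula defines compatible maps
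at all smaller levels at $S$. The group $\tilde C_S$ permutes the components
above $X$ of the limit over these levels transitively. So after changing the
$S$-component $h_S$ of $h$, we may assume that $u$ is a compatible system of
maps $\Omega\to X_U^{an}$.

Let $\Theta$ be the group of all $\gamma\in H'(\Q)$ such that
$h^{-1}\gamma h$ lies in $C^{S'}$ away from $S'$. It is $S'$-arithmetic. It is
dense in $J$ by strong approximation, because $H_S$ is not compact. For
$\gamma\in\Theta$ we have
\begin{equation}\label{uequi}
u(\gamma z)=[z,\nu,\gamma^{-1}h]=u(z)\cdot(h_S^{-1}\gamma^{-1}h_S).
\end{equation}
The Hecke structure therefore makes $P=u^*T$ a $\Theta$-equivariant torsor on
$\Omega$. If $h_S^{-1}\gamma h_S\in\tilde C_S$, then $\gamma$ acts on
$P=T\times_X\Omega$ through the second factor alone.

{\it Claim:} The torsor $T$ is trivialized by a congruence covering of $X$ whose
level at $S$ is $\tilde C_S$.

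By Proposition~\ref{ext} and Lemma~\ref{split}, the torsor $P$ admits a
continuous action of $J$. (This action need not extend the given action of
$\Theta$.) By Proposition~\ref{sw}, $P$ is trivial on some $\Sigma_i$. Let
$\Sigma$ be a component of $\Sigma_i$. It is stable under $J$, since $J$ has no
proper subgroup of finite index. So $\Theta$ acts on the trivial torsor
$P\times_\Omega\Sigma$, by the given action on $P$ and through $J$ on $\Sigma$.
This action is described by a homomorphism $\rho'\colon\Theta\to\Phi$.

By Theorem~\ref{known} b) there is an open normal subgroup $C_1^{S'}$ of
$C^{S'}$ such that $\rho'(\gamma)=1$ whenever $h^{-1}\gamma h$ lies in
$C_1^{S'}$ away from $S'$. Put
$$C_1=C_{q,i}\times\tilde C_S\times C_1^{S'}.$$
The image of $\Sigma\times\{(\nu,h)\}$ in $\Sh_{C_1}^{an}$ is a connected
component $X_1^{an}=\Theta_1\backslash\Sigma$. Here $\Theta_1\subset G'(\Q)$ is
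the stabilizer of $\Sigma$, of $\nu$ and of the class of $h$.

The multiplier and the determinant of an element of $\Theta_1$ are units at all
finite places. So they are roots of unity, and they equal $1$ by our assumption
on the level at the auxiliary prime. Thus $\Theta_1\subset\ker\rho'$. By the
remark after \eqref{uequi}, the action of $\Theta_1$ on $P\times_\Omega\Sigma$
is the descent datum of $T\times_XX_1$. Hence a section over $\Sigma$ descends
to $X_1^{an}$, and by GAGA the torsor $T$ is trivial on $X_1$. This proves the
claim.

Since $C_1$ is normal in $C$, the covering $X_1\to X$ belongs to the subgroup
$\Gamma\cap C_1$. So $\rho$ is trivial on $\Gamma\cap C_1$. Let
$\Gamma_1\subset\Gamma_S$ be the $S$-congruence subgroup of level
$C_{q,i}\times C_1^{S'}$. Then $\Gamma\cap C_1=\Gamma_1\cap C_S$. Hence
$\rho|\Gamma_1$ is continuous for the topology induced from $H_S$.

The group $\Gamma_1$ is dense in $H_S$ by strong approximation, because $H(\R)$
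is not compact. So $\rho|\Gamma_1$ extends to a homomorphism $H_S\to\Phi$. Each
factor of $H_S$ is the group of points of an isotropic simply connected simple
group over a local field, and has no proper subgroup of finite index. Therefore
$\rho$ is trivial on $\Gamma_1$.\hfill$\Box$
\end{se}

\section{The fundamental group of the special fibre}\label{end}

\begin{se}
{\it Proof of Theorem \ref{C}.}
Let $\Gamma'$ be the group of a split covering, and let $\Delta$ be as in
Theorem~\ref{A}. If $B=M_n(E)$, then Theorem~\ref{known} b) applies to
$(H,\{v\})$, since $H$ is isotropic at $v$ and at one real place. If $B$ is of
Drinfeld type, then $p\neq q$, because $p$ is inert in $K$, and
Theorem~\ref{B} applies to $S=\{p\}$. In both cases $\Delta$ is a congruence
subgroup of $\Gamma_{\{v\}}$. This proves a).

Now let $B$ be of Drinfeld type. A connected finite \'etale covering of $X_0$ is
split if and only if $R$ acts trivially on its geometric fibre. So it suffices
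to show that the tower of levels prime to $p$ consists of split coverings, is
cofinal among them, and has the stated Galois group.

Let $C_1^p\subset C^p$ be open and normal, and put $C_1=C_pC_1^p$. Let $X_{1,0}$
be the variety defined as $X_0$ but at level $C_1$. The projection
$X_{1,0}\to X_0$ is finite \'etale, and it is split by \ref{frob}. Over $k$ it is
Galois with group $\Gamma/(\Gamma\cap C_1)$.

A morphism over $\cX_k$ between two split coverings is defined over $\F_{p^2}$.
Indeed, it agrees with its Frobenius conjugate on the fibre above a superspecial
point, and hence everywhere. In particular $X_{1,0}\to X_0$ is Galois with the
same group.

By a), the group of any split covering $X_0'$ contains some $\Gamma\cap C_1$.
The specialization map $\pi_1(X)\to\pi_1(\cX_k)$ is surjective, so $X_{1,0}$
dominates $X_0'$ over $k$, and therefore over $\F_{p^2}$. We conclude that
$$\pi_1(X_0)/R=\varprojlim_{C_1^p}\Gamma/(\Gamma\cap C_1).$$
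By strong approximation the right hand side is $C^p\cap H(\A_f^p)$.\hfill$\Box$
\end{se}

\end{document}
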